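\documentclass[12pt]{article}
\usepackage[round]{natbib}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ylo}{\underline{y}}
\newcommand{\yhi}{\overline{y}}

\begin{document}
\title{Stochastic Comparative Statics in the Interest Rate and\\ Uniqueness of Equilibrium in Bewley Economies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textsc{Abstract}:
\begin{quote}
The stationary equilibrium of the Aiyagari model is known to be unique when the coefficient of relative risk aversion $\gamma$ is at most one. We prove that it is unique for every $\gamma$ when income is independent over time, and we determine how much serial dependence can be allowed. Let $\Delta$ be the largest odds ratio of the income transition kernel. For $\gamma>1$, every Cobb--Douglas economy with $\Delta<(\gamma/(\gamma-1))^{\gamma}$ has exactly one stationary equilibrium, and no larger constant has this property. In particular, $\Delta\le e$ suffices for all $\gamma$. The same condition gives uniqueness in Huggett's pure-credit economy. These results follow from a stochastic comparative statics theorem that does not require ordered policy functions: the stationary wealth distribution rises with the interest rate in the increasing convex order, and the interest elasticity of aggregate savings obeys a sharp lower bound. We also disprove the conjecture that multiplicity requires a negative net return.
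\end{quote}

\noindent MSC2020 subject classification: 90C40, 91B50, 60E15

\section{Introduction}

How does the long-run wealth of a population respond to the interest rate? In the incomplete-markets models of \cite{huggett93} and \cite{aiyagari94}, the answer decides whether the stationary equilibrium is unique. The question is difficult for two reasons. A higher return has an income effect that can lower savings, and aggregate wealth is an integral with respect to a stationary distribution that has no closed form.

\cite{light19} calls questions of this kind \emph{stochastic comparative statics} and develops a method for answering them in Markov decision processes. One first shows that a change in a parameter raises the policy function in every state. Monotonicity or convexity of the dynamics then carries the inequality to future periods and to the stationary distribution.\footnote{Related arguments appear in \cite{muller02}, \cite{huggett04}, \cite{acemoglu15} and \cite{jensen18}.} When the parameter is the interest rate, the first step has been carried out for relative risk aversion $\gamma\le1$. This is the basis of the uniqueness theorems of \cite{light20,light21} and \cite{achdou22}.

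Applications often take $\gamma>1$, and in that range uniqueness can fail. \cite{acikgoz18} and \cite{walshyoung24} compute Aiyagari economies with several stationary equilibria, and \cite{walsh26} proves that one such economy exists. To our knowledge, uniqueness for $\gamma>1$ has been open even for independent income shocks, the case that Aiyagari analyzed theoretically.\footnote{\cite{todawalsh24} survey the problem. \cite{toda17} obtains uniqueness and multiplicity results for an explicitly solvable economy with exponential utility and no borrowing constraint. \cite{proehl18} states a uniqueness result for recursive equilibria with aggregate risk that does not restrict $\gamma$. That is a different equilibrium concept, and Walsh's example rules out an unconditional statement for stationary equilibria.}

This paper settles that case and finds the exact threshold for serial dependence, measured by the largest odds ratio $\Delta$ of the income transition kernel. Independence corresponds to $\Delta=1$. For $\gamma>1$, we prove that the Cobb--Douglas Aiyagari economy has exactly one stationary equilibrium if
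\begin{equation}\label{eq:threshold}
\Delta<\Delta^{*}(\gamma):=\Big(\frac{\gamma}{\gamma-1}\Big)^{\gamma}.
\end{equation}
There is no restriction on the discount factor, the size of the shocks, the capital share or the depreciation rate. If $\Delta^{*}(\gamma)$ is replaced by any larger number, some economy that satisfies the bound has at least three equilibria. The threshold tends to infinity as $\gamma\downarrow1$, equals $4$ at $\gamma=2$, and decreases to $e$ as $\gamma\to\infty$. Our uniqueness results also cover borrowing, other technologies, permanent differences among agents, and Huggett's economy.

The proof compares the two policy functions on average. We evaluate the policy for the higher interest rate along the stationary process generated by the lower one. Stationarity lets us cancel the forward-looking terms in a truncated difference of the two Euler equations. What remains is a majorization inequality: increases in consumption are dominated, in the increasing convex order, by the current income effect net of the substitution effect. A rearrangement argument and the concavity of the consumption function then sign the change in aggregate wealth.\footnote{Concavity is due to \cite{carroll96}, and \cite{huggett04} uses it to compare wealth distributions when income risk changes. The rearrangement step is a variant of a classical argument of \cite{hardy52}. In static two-good economies, \cite{geanakoplos18} also obtain uniqueness by signing an aggregate income effect through an ordering of the agents.}

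Condition (\ref{eq:threshold}) excludes the highly persistent income processes used in much quantitative work, and we make no uniqueness claim for them. Our examples show that the condition cannot be replaced by a positive bound on the autocorrelation of income. Nor can it be replaced by the requirement that net returns be positive, as \cite{walsh26} conjectures.

Section \ref{sec:model} describes the savings problem. Section \ref{sec:scs} develops the comparison method, and Section \ref{sec:rate} applies it to the interest rate. Section \ref{sec:app} contains the results on uniqueness and multiplicity. Section \ref{sec:summary} summarizes, and the proofs are collected in the Appendix.

\section{The model}\label{sec:model}

An exogenous state $z_t$ follows a Markov kernel $Q$ on a Borel space $Z$. Income is $y_t=y(z_t)$, where $y:Z\to[\ylo,\yhi]$ is measurable and $0<\ylo\le\yhi<\infty$. The gross return is $R>0$. An agent with wealth $x_t$ chooses consumption $c_t$ and the face value $b_t$ of a one-period bond to maximize $\E\sum_{t\ge0}\beta^{t}u(c_t)$ subject to
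\[
c_t+b_t/R=x_t,\qquad x_{t+1}=b_t+y_{t+1},\qquad c_t\ge0,\quad b_t\ge0 .
\]
Here $0<\beta<1$ and $u'(c)=c^{-\gamma}$ with $\gamma>0$. Borrowing is introduced in Section \ref{sec:app}. We maintain the following assumption, whose second part says that lifetime income is risky.

\begin{assumption}\label{as:basic}
(i) $Q$ has a unique invariant distribution $\nu$.

(ii) Under the stationary chain, there is no $R\ge1/\beta$ for which $\sum_{t\ge1}R^{-t}y_t$ is almost surely a function of $z_0$.
\end{assumption}

We write $L=\int y\,d\nu$ and $\theta=(\beta R)^{1/\gamma}$. The word ``increasing'' is used in the weak sense. The next proposition collects standard facts.\footnote{See \cite{carroll96}, \cite{li14}, \cite{acikgoz18} and \cite{ma20}. The Appendix gives a proof for our setting, based on the contraction argument of Li and Stachurski.}

\begin{proposition}\label{pr:basic}
Let $\beta R<1$.

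(i) The optimal plan is unique. It is given by a consumption function $c(x,z)$ and the policy function $g(x,z)=R(x-c(x,z))$. In the variable $x$, the function $c$ is increasing and concave, and $g$ is increasing, convex and $\theta$-Lipschitz. Moreover, $\min\{x,\ylo\}\le c\le x$ and $g\le\theta x$.

(ii) For $b\ge0$, define
\[
J(b,z)=\beta R\int c(b+y(z'),z')^{-\gamma}Q(z,dz'),\qquad C(b,z)=J(b,z)^{-1/\gamma}.
\]
Then $C$ is positive and concave in $b$, its right derivative $C'$ in $b$ is finite and strictly positive, and $J$ is convex in $b$. The Euler conditions hold:
\begin{equation}\label{eq:euler}
c(x,z)\le C(g(x,z),z),\quad\text{with equality if }g(x,z)>0 .
\end{equation}

(iii) The process $(x_t,z_t)$ has a unique stationary distribution $\pi$. Under $\pi$ we have $b_t\le\theta\yhi/(1-\theta)$.

(iv) The number $\int g\,d\pi$ is continuous in $(R,y)$, where $y$ carries the supremum norm. So is $C(b,z)$, uniformly over $z\in Z$ and over $b$ in bounded sets.
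\end{proposition}

\subsection{Notation and definitions}

Aggregate bond holdings are
\[
B(R)=\int g\,d\pi=\int x\,d\pi-L,
\]
so aggregate savings are $B(R)/R$. Let $P$ be the transition kernel of $(x_t,z_t)$. When two returns $R_1$ and $R_2$ are compared, a subscript on $c,g,J,C,P$ or $\pi$ identifies the return.

Let $\mathcal G$ be the set of measurable functions $G(x,z)$ that are increasing and convex in $x$, Lipschitz in $x$ uniformly in $z$, and bounded at $x=\ylo$. We write $\mu_2\succeq_{ICX}\mu_1$ if $\int G\,d\mu_2\ge\int G\,d\mu_1$ for all $G\in\mathcal G$.

\begin{definition}
(i) The \emph{likelihood ratio} $\Lambda$ and the \emph{odds ratio} $\Delta$ of $Q$ are the smallest constants such that
\[
Q(z,E)\le\Lambda\,Q(\tilde z,E),\qquad
Q(z,E)\,Q(\tilde z,\tilde E)\le\Delta\,Q(\tilde z,E)\,Q(z,\tilde E)
\]
for all states $z,\tilde z$ and Borel sets $E,\tilde E$. They are infinite if no such constants exist.\footnote{The number $\log\Delta$ is the projective diameter of $Q$ in the sense of \cite{birkhoff57}.}

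(ii) A \emph{weight} is a function $W(b,z)=\int w(b,z')Q(z,dz')$, where $w$ is measurable, bounded, nonnegative and increasing in $b$.
\end{definition}

For a positive matrix, $\Delta=\max Q_{ik}Q_{jl}/(Q_{jk}Q_{il})$. In general $1\le\Lambda\le\Delta\le\Lambda^2$, and $\Delta=1$ exactly when $Q(z,\cdot)$ does not depend on $z$. Both defining inequalities extend by linearity from indicator functions to nonnegative measurable functions.

Assumption \ref{as:basic} holds in each of the following cases, which cover all of our applications (see the Appendix):
\begin{itemize}
\item $\Delta<\infty$ and income is not almost surely constant;
\item the chain is finite and irreducible, $y$ is not constant, and a state with the highest income can follow itself.
\end{itemize}

\section{Main results}\label{sec:main}

The results of Section \ref{sec:scs} hold for any degree of persistence. The bound on persistence is introduced in Section \ref{sec:rate}.

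\subsection{Stochastic comparative statics without ordered policies}\label{sec:scs}

Fix $0<R_1<R_2<1/\beta$ and put $\lambda=R_2/R_1$. Let $(x_t,z_t,c_t,b_t)$ be the stationary optimal process for $R_1$. The choices that would be made at the same states under $R_2$ are
\[
\hat c_t=c_2(x_t,z_t),\qquad\hat b_t=g_2(x_t,z_t).
\]
Let $\mu^t=\pi_1P_2^{\,t}$. This is the distribution of states $t$ periods after an unexpected and permanent rise in the return from $R_1$ to $R_2$.

The first result uses the induction behind Theorem 1 of \cite{light19} and Chapter 5 of \cite{muller02}. Since the initial distribution is stationary, it is enough to order weighted averages of the two policies.

\begin{proposition}\label{pr:average}
Let $\eta\ge0$, and suppose that every weight $W$ satisfies
\begin{equation}\label{eq:average}
\E\big[W(b_t,z_t)(\hat b_t-b_t)\big]\ge\eta\,\E\big[W(b_t,z_t)b_t\big].
\end{equation}
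Then $\pi_2\succeq_{ICX}\mu^{t+1}\succeq_{ICX}\mu^t$ for all $t\ge0$, and $B(R_2)\ge(1+\eta)B(R_1)$.
\end{proposition}

If consumption did not change, we would have $\hat b_t=\lambda b_t$. To establish (\ref{eq:average}) we must therefore bound the increases in consumption. We measure them by
\begin{equation}\label{eq:v}
v_t=\frac{R_2(\hat c_t-c_t)^+}{(\lambda-1)c_t}=\frac{(\lambda b_t-\hat b_t)^+}{(\lambda-1)c_t}.
\end{equation}
Let $p=\min\{1,1/(\lambda\gamma)\}$, and define
\[
f(b,z)=\frac{b-p\,C_2(b,z)/C_2'(b,z)}{C_1(b,z)},\qquad
s(b,z)=-J_2'(b,z)=\frac{\gamma\,C_2'(b,z)}{C_2(b,z)^{1+\gamma}} .
\]
The first term in $f$ is the income effect of the current period, and the second is the substitution effect. Write $f_t=f(b_t,z_t)$ and $s_t=s(b_t,z_t)$.

An agent's consumption responds to all future income effects, so $v_t$ need not be bounded by $f_t$ state by state. Theorem \ref{th:major} shows that it is bounded in distribution.

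\begin{theorem}\label{th:major}
For every $\tau\ge0$,
\[
\E\big[s_tc_t\,(v_t-\tau)^+\big]\le\E\big[s_tc_t\,(f_t-\tau)^+\big].
\]
\end{theorem}

The following lemma converts such an inequality into a comparison of weighted means.

\begin{lemma}\label{le:rearr}
Let $v,f,\bar f,\rho$ be measurable functions on a finite measure space $(\Omega,\mu)$. Assume that $v$ and $\bar f$ are nonnegative and bounded, that $\rho\ge0$, and that $f\le\bar f$. Suppose that

(a) $\int(v-\tau)^+d\mu\le\int(f-\tau)^+d\mu$ for all $\tau\ge0$;

(b) $f(\omega)>\bar f(\tilde\omega)$ implies $\rho(\omega)\ge\rho(\tilde\omega)$.

\noindent Then $\int\rho v\,d\mu\le\int\rho\bar f\,d\mu$.
\end{lemma}

\subsection{A change in the interest rate}\label{sec:rate}

We apply Lemma \ref{le:rearr} with $\rho=W/s$ and with $\bar f$ proportional to $b/C_1$. When shocks are independent, both are increasing functions of $b$ alone, so condition (b) is automatic. With dependent shocks, the two functions can rank states differently. The substitution term in $f$ absorbs this disagreement under the following assumption. Let
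\[
\zeta=\max\{1-1/\gamma,\,0\},\qquad\chi=1-\zeta\Lambda^{1/\gamma}.
\]

\begin{assumption}\label{as:dep}
$\Delta<\infty$, $\ \zeta^{\gamma}\Lambda<1$, and $\zeta^{\gamma+1}\Delta<1$.
\end{assumption}

Assumption \ref{as:dep} implies that $\chi>0$. It is weaker than (\ref{eq:threshold}), because $\Lambda\le\Delta$. It holds for every $\gamma>0$ when $\Delta\le e$, and in particular when shocks are independent. For $\gamma=2$ it reads $\Lambda<4$ and $\Delta<8$, which allows a symmetric two-state chain to have autocorrelation $0.47$.

\begin{theorem}\label{th:rate}
Suppose that Assumption \ref{as:dep} holds, and let $0<R_1<R_2<1/\beta$.

(i) $\pi_2\succeq_{ICX}\pi_1$.

(ii) $B(R_2)\ge(R_2/R_1)^{\chi}B(R_1)$.

(iii) If $R_2$ is sufficiently close to $R_1$, or if $\Delta=1$, then $\mu^{t+1}\succeq_{ICX}\mu^t$ for all $t\ge0$.
\end{theorem}

For $\gamma>1$, part (ii) says that the elasticity of aggregate savings with respect to $R$ is at least
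\[
-\Big(1-\frac1\gamma\Big)\Lambda^{1/\gamma}>-1 .
\]
With independent shocks the bound is $1/\gamma-1$. Theorem \ref{th:sharp} shows that these bounds are best possible. Thus aggregate savings can fall when the return rises, even with independent shocks, but their value including interest cannot. For $\gamma\le1$ we recover the known monotonicity of aggregate savings.

The constant $\Lambda$ can be reduced when the range of income is known.

\begin{corollary}\label{co:range}
Suppose that $\yhi/\ylo\le\Gamma$. Then Theorem \ref{th:rate} remains true if, in Assumption \ref{as:dep} and in $\chi$, we replace $\Lambda$ by
\[
\Lambda_\Gamma=\sup\Big\{\frac{\int\phi(z')Q(z,dz')}{\int\phi(z')Q(\tilde z,dz')}\;:\;z,\tilde z\in Z,\ \phi\text{ measurable},\ 1\le\phi\le\Gamma^{\gamma}\Big\}.
\]
\end{corollary}

\section{Applications}\label{sec:app}

Consider a unit mass of agents with independent income histories. An agent earns $wy_t$, where $w>0$ is the wage, and faces the credit limit $b_t\ge-wD$. We assume that $D\ge0$ and $(1-\beta)D<\ylo$, so the debt can be serviced at every return below $1/\beta$. As in \cite{huggett93}, the limit applies to the face value of the debt. The case $D=0$ is the usual no-borrowing constraint.

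In the variable $b_t/w+D$, the agent solves the problem of Section \ref{sec:model} with income $y-(1-1/R)D$. For $R<1/\beta$, aggregate net bond holdings are therefore $wB_D(R)$, where
\[
B_D(R)=B\big(R;\,y-(1-1/R)D\big)-D
\]
and the second argument of $B$ indicates the income function. Parts (i) and (ii) of the next proposition are the familiar ingredients of existence proofs \citep{aiyagari94,acikgoz18}. Part (iii) comes from Theorem \ref{th:rate}.

\begin{proposition}\label{pr:supply}
(i) $B_D$ is continuous on $(0,1/\beta)$, equals $-D$ for small $R$, and tends to infinity as $R\uparrow1/\beta$.

(ii) If $R\ge1/\beta$, no optimal policy with positive consumption and finite value has a stationary distribution.

(iii) Under Assumption \ref{as:dep}, $R^{-\chi}(B_D(R)+D)$ is increasing on $(0,1/\beta)$.
\end{proposition}

\subsection{Production economies}

A competitive firm produces $F(k)$ per unit of labor, where $k>0$ is capital per unit of labor, $F(0)\ge0$, and $F'>0>F''$. Capital depreciates at rate $\delta\in[0,1]$. Factor prices are
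\[
R(k)=1-\delta+F'(k),\qquad w(k)=F(k)-kF'(k).
\]
A \emph{stationary equilibrium} consists of a number $k$, a policy that is optimal at these prices (with positive consumption and finite value), and a stationary distribution for that policy under which aggregate savings equal $kL$. By Propositions \ref{pr:basic} and \ref{pr:supply}, equilibria correspond one-to-one to the solutions of
\begin{equation}\label{eq:clear}
B_D(R(k))=L\,\frac{R(k)\,k}{w(k)},\qquad R(k)<1/\beta .
\end{equation}

\begin{theorem}\label{th:aiyagari}
Suppose that Assumption \ref{as:dep} holds.

(i) If $F(k)=k^{\alpha}$ with $0<\alpha<1$, there is exactly one stationary equilibrium.

(ii) More generally, there is at most one stationary equilibrium if $R(k)k/w(k)$ is increasing on $\{k:R(k)<1/\beta\}$. This is the case if the elasticity of substitution $\epsilon(k)$ and the capital share $\alpha(k)$ satisfy
\[
\epsilon(k)\ge1-\beta(1-\delta)(1-\alpha(k))
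\]
on that set, and in particular if $\epsilon(k)\ge1$.
\end{theorem}

\subsection{Pure-credit economies}

In the economy of \cite{huggett93} there is no firm, $w=1$, and bonds are in zero net supply. The market-clearing condition is $B_D(R)=0$.

\begin{theorem}\label{th:huggett}
If Assumption \ref{as:dep} holds and $D>0$, the pure-credit economy has exactly one stationary equilibrium.
\end{theorem}

Theorems \ref{th:aiyagari} and \ref{th:huggett} also hold with finitely many permanent types of agents. Each type may have its own $(\beta,\gamma,Q,y,D)$, provided that it satisfies our assumptions. The proofs apply to the population average of the functions $B_D$, with $\beta$ taken to be the largest discount factor.

By Corollary \ref{co:range}, both theorems remain true with $\Lambda_\Gamma$ in place of $\Lambda$, where
\[
\Gamma=\frac{\yhi-(1-\beta)D}{\ylo-(1-\beta)D}.
\]
For example, Huggett's calibration has $\gamma=1.5$, $\beta=0.99322$, and incomes $1$ and $0.1$. The probability of high income is $0.925$ after high income and $0.5$ after low income. With his tightest credit limit, $D=2$, we find $\Lambda_\Gamma<5.19<3^{1.5}$ and $\Delta=37/3<3^{2.5}$. That economy therefore has a unique stationary equilibrium.

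\subsection{Multiple equilibria}

We now show that the constants in our results cannot be improved. Throughout this section $D=0$. The examples involve a rare and severe loss of income, a source of multiplicity identified by \cite{acikgoz18}, \cite{walshyoung24} and \cite{walsh26}. They use extreme parameter values and are not meant as calibrations.

\begin{theorem}\label{th:sharp}
Fix $\gamma>1$ and $\beta\in(0,1)$.

(i) Let $\Lambda_0\ge1$ and $\varepsilon>0$. There are a two-state income process with $\Lambda=\Lambda_0$ and $\Delta<\Lambda_0+\varepsilon$, and returns $R_1<R_2<1/\beta$, such that
\[
B(R_2)<(R_2/R_1)^{\chi+\varepsilon}B(R_1).
\]

(ii) For every $\Delta_0>\Delta^*(\gamma)$, there is a Cobb--Douglas economy with two income states and $\Delta<\Delta_0$ that has at least three stationary equilibria. The autocorrelation of income can be taken arbitrarily close to zero.
\end{theorem}

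These examples, like Walsh's, have equilibria with $R<1$. \cite{walsh26} conjectures that multiplicity is impossible without negative net returns. The next proposition disproves this within his class of economies.

\begin{proposition}\label{pr:positive}
Fix $\beta\in(0,1)$ and $\delta\in(0,1]$. For every sufficiently large $\gamma$, there is a Cobb--Douglas economy that has at least three stationary equilibria and in which every stationary equilibrium has $R>1$. Its income chain is finite and irreducible, and its lowest income state can follow itself.
\end{proposition}

\section{Summary}\label{sec:summary}

Stationary distributions can be compared without first ordering the policy functions. In the savings problem, this yields a sharp lower bound on the interest elasticity of aggregate savings. It also yields uniqueness in the Aiyagari and Huggett models for every degree of risk aversion when income is independent or moderately dependent. For Cobb--Douglas economies with $\gamma>1$, the critical odds ratio is $(\gamma/(\gamma-1))^{\gamma}$. Above it, a uniqueness theorem must use further information about the economy.

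\section{Appendix}

We write $m_t=c_t^{-\gamma}$, and $\E_t$ denotes expectation conditional on the history up to period $t$.

\subsection{Proofs of the results in Section \ref{sec:model}}

\begin{proof}[Sufficient conditions for Assumption \ref{as:basic}]
Let $\Delta<\infty$. Doeblin's condition gives a unique invariant distribution $\nu$, and $\Lambda^{-1}\nu\le Q(z,\cdot)\le\Lambda\nu$. The law of $(z_0,z_1)$ is therefore equivalent to $\nu\otimes\nu$. If $\sum_{t\ge1}R^{-t}y_t=Y(z_0)$ almost surely, then $RY(z_0)=y(z_1)+Y(z_1)$ almost surely. Both sides must be constant, so $y$ is almost surely constant.

In the finite case, suppose that the same identity holds and start the chain in a state $z$ that has the highest income and can follow itself. Arbitrarily long stays in $z$ have positive probability, so $Y(z)=y(z)/(R-1)$. Income then equals $y(z)$ forever, which contradicts irreducibility.
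\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:basic}]
\emph{The Euler operator.} Let $\mathcal C$ be the set of measurable functions $c$ on $(0,\infty)\times Z$ that are increasing and concave in $x$ and satisfy $\min\{x,\ylo\}\le c\le x$. Such functions are $1$-Lipschitz in $x$. The set $\mathcal C$ is complete under the metric $\|c^{-\gamma}-\tilde c^{-\gamma}\|_\infty$.

Given $c\in\mathcal C$, define $J$ and $C$ as in part (ii). Then
\[
C(b,z)=\theta^{-1}M_z[c(b+y(\cdot),\cdot)],\qquad M_z[\phi]=\Big(\int\phi(z')^{-\gamma}Q(z,dz')\Big)^{-1/\gamma}.
\]
The mean $M_z$ is monotone and positively homogeneous, and it is superadditive by the reverse Minkowski inequality. Hence $C$ is increasing and concave on $b>-\ylo$, and $C\ge\ylo/\theta$ for $b\ge0$. It follows that $J=C^{-\gamma}$ is convex.

Put $g(x,z)=0$ if $x\le C(0,z)$. Otherwise let $g(x,z)$ be the solution $b$ of $b/R+C(b,z)=x$. Then $g$ is increasing and convex in $x$, and
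\[
Tc:=x-g/R=\min\{x,C(g,z)\}
\]
belongs to $\mathcal C$. If $Tc<T\tilde c$ at some state, then $g>\tilde g\ge0$ there, and
\[
(Tc)^{-\gamma}=J(g,z)\le J(\tilde g,z)\le(T\tilde c)^{-\gamma}+\beta R\,\|c^{-\gamma}-\tilde c^{-\gamma}\|_\infty .
\]
Thus $T$ is a contraction, and its fixed point $c$ satisfies (\ref{eq:euler}). We will repeatedly use the following consequence: a closed property that holds for the function $x$ and is preserved by $T$ holds for the fixed point.

\emph{Slopes.} Let $\kappa=(1-\theta/R)^+$. If all slopes of $c$ are at least $\kappa$, superadditivity shows that those of $b/R+C(b,z)$ are at least $1/R+\kappa/\theta\ge1/\theta$. Then $g$ is $\theta$-Lipschitz, and all slopes of $Tc$ are at least $\kappa$. At the fixed point, therefore, $g$ is $\theta$-Lipschitz and $g\le\theta x$.

Let $\bar m(x)=\sup_zc(x,z)^{-\gamma}$. At each state either $c\ge x/2$ or $g\ge Rx/2$, so
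\[
\bar m(x)\le\max\{(x/2)^{-\gamma},\,\beta R\,\bar m(Rx/2)\}.
\]
Hence $\bar m(x)\to0$ as $x\to\infty$. The concave function $C(\cdot,z)$ is then unbounded, and so $C'>0$.

\emph{Optimality.} Consider a plan that satisfies the Euler conditions and has bounded $m_t$ and $b_t$, as the plan generated by $c$ does. Let $(\tilde c_t,\tilde b_t)$ be any feasible plan from the same initial state. Concavity of $u$ and summation by parts give
\[
\E\sum_{t=0}^{n}\beta^t\big(u(\tilde c_t)-u(c_t)\big)\le-\frac1R\sum_{t<n}\beta^t\E\big[(m_t-\beta R\,\E_tm_{t+1})(\tilde b_t-b_t)\big]+\frac{\beta^n}{R}\E[m_nb_n].
\]
Each term of the sum on the right is nonnegative, and the last term tends to zero. The plan is therefore optimal. It is the only optimal plan because $u$ is strictly concave.

\emph{Stationarity.} Take a two-sided stationary chain $(z_t)$, and iterate $b_t=g(b_{t-1}+y_t,z_t)$ from $b_{-n}=0$. These maps are $\theta$-contractions that preserve $[0,\theta\yhi/(1-\theta)]$. As $n\to\infty$ the iterates converge to a stationary process. Any stationary distribution has $z$-marginal $\nu$, and two wealth paths with the same shocks approach each other geometrically. This proves uniqueness.

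\emph{Continuity.} Let $(\tilde R,\tilde y)\to(R,y)$, and use a common lower bound $\ylo$ in the definition of $\mathcal C$. Let $c$ be the fixed point for $(R,y)$. We have $Tc=\min\{x,K(x-Tc,z)\}$ with $K(a,z)=C(Ra,z)$. Define $\tilde T$ and $\tilde K$ from the same $c$ and the new parameters. Since $c(\ell x,z)\le\ell c(x,z)$ for $\ell\ge1$, the ratio $\tilde K/K$ tends to one uniformly. Since $K$ and $\tilde K$ are increasing in $a$, so does $\tilde Tc/Tc$. Thus $\tilde Tc\to c$ in $\mathcal C$, and the contraction property shows that the fixed points converge in $\mathcal C$. Consequently $c$, $g$ and $C$ converge uniformly in $z$ and on bounded sets of their first argument. By the $\theta$-Lipschitz property, the stationary processes $b_t$ converge uniformly as well.
\end{proof}

\subsection{Proofs of the results in Section \ref{sec:scs}}

\begin{proof}[Proof of Proposition \ref{pr:average}]
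Let $G\in\mathcal G$. Let $w(b,z')$ be the right derivative of $G(\cdot,z')$ at $b+y(z')$, and let $W$ be the corresponding weight. By stationarity, convexity and (\ref{eq:average}),
\begin{align*}
\int G\,d\mu^1-\int G\,d\mu^0&=\E\big[G(\hat b_t+y_{t+1},z_{t+1})-G(b_t+y_{t+1},z_{t+1})\big]\\
&\ge\E\big[W(b_t,z_t)(\hat b_t-b_t)\big]\ge\eta\,\E\big[W(b_t,z_t)b_t\big]\ge0 .
\end{align*}
The operator $P_2$ maps $\mathcal G$ into itself, because $g_2$ is increasing, convex and Lipschitz in $x$. Applying the inequality to $P_2^{\,t}G$ gives $\mu^{t+1}\succeq_{ICX}\mu^t$. Wealth paths with the same shocks approach each other geometrically, so $\int G\,d\mu^t\to\int G\,d\pi_2$. Hence $\pi_2\succeq_{ICX}\mu^t$. For $G=x$ we have $W=1$, and
\[
B(R_2)\ge\int x\,d\mu^1-L\ge(1+\eta)B(R_1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:major}]
Fix $\tau\ge0$, and put
\[
\ell=\big(1+(\lambda-1)\tau/R_2\big)^{-\gamma},\qquad\hat m_t=\hat c_t^{\,-\gamma},\qquad d_t=(\ell m_t-\hat m_t)^+ .
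\]
The process $d_t$ is stationary and bounded. By (\ref{eq:v}), the event $A_t=\{v_t>\tau\}$ coincides with $\{d_t>0\}$.

On $A_t$ we have $c_t<\hat c_t\le x_t$, so $b_t>0$. The Euler condition for $R_1$ therefore holds with equality on $A_t$:
\[
c_t=C_1(b_t,z_t),\qquad m_t=\beta R_1\E_tm_{t+1}.
\]
The Euler condition for $R_2$ gives $\hat m_t\ge J_2(\hat b_t,z_t)$. Since $x_{t+1}=b_t+y_{t+1}$, we also have $\beta R_1\E_t\hat m_{t+1}=J_2(b_t,z_t)/\lambda$. Hence, on $A_t$,
\begin{align*}
d_t&\le\beta R_1\E_t[\ell m_{t+1}-\hat m_{t+1}]+J_2(b_t,z_t)/\lambda-J_2(\hat b_t,z_t)\\
&\le\beta R_1\E_td_{t+1}+s_t(\hat b_t-b_t)-(1-1/\lambda)J_2(b_t,z_t)\\
&\le\beta R_1\E_td_{t+1}+s_t\Big(\hat b_t-b_t-(\lambda-1)p\,\frac{C_2(b_t,z_t)}{C_2'(b_t,z_t)}\Big)\\
&=\beta R_1\E_td_{t+1}+(\lambda-1)s_tc_t(f_t-v_t).
\end{align*}
The second line uses the convexity of $J_2$. The third uses $J_2=sC_2/(\gamma C_2')$ and $p\le1/(\lambda\gamma)$. The last uses $\hat b_t=\lambda b_t-(\lambda-1)c_tv_t$, which holds on $A_t$.

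Outside $A_t$ we have $d_t=0\le\beta R_1\E_td_{t+1}$. All the terms above are bounded, since $s\le\gamma\ylo^{-1-\gamma}$. Taking expectations and using stationarity, we obtain
\[
0\le(1-\beta R_1)\E d_t\le(\lambda-1)\,\E\big[s_tc_t(f_t-v_t)1_{A_t}\big].
\]
It follows that
\[
\E[s_tc_t(v_t-\tau)^+]=\E[s_tc_t(v_t-\tau)1_{A_t}]\le\E[s_tc_t(f_t-\tau)1_{A_t}]\le\E[s_tc_t(f_t-\tau)^+].\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:rearr}]
Fix $r\ge0$ such that $U=\{\rho>r\}$ is nonempty, and let $\tau=\inf_U\bar f\ge0$. By (b), $f\le\tau$ outside $U$. By (a),
\[
\int_Uv\,d\mu\le\int(v-\tau)^+d\mu+\tau\mu(U)\le\int(f-\tau)^+d\mu+\tau\mu(U)=\int_U\max\{f,\tau\}\,d\mu\le\int_U\bar f\,d\mu .
\]
Integrating over $r$ proves the lemma.
\end{proof}

\subsection{Proofs of the results in Section \ref{sec:rate}}

\begin{proof}[Proof of Theorem \ref{th:rate}]
Fix a compact interval $I\subset(0,1/\beta)$ and a number $\chi_0\in(0,\chi)$. Let $\bar b$ bound the stationary bond holdings for all returns in $I$. We first treat nearby returns $R_1<R_2$ in $I$.

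\emph{Step 1: choice of the step size.} Let $K\ge1$ be the smallest constant such that $K^{-1}\le C_1/C_2\le K$ on $[0,\bar b]\times Z$. As $\lambda\downarrow1$ we have $1-p\to\zeta$. By Proposition \ref{pr:basic}(iv), we also have $K\to1$ uniformly on $I$. Assumption \ref{as:dep} therefore provides $\lambda_0>1$ such that $\lambda\le\lambda_0$ implies
\begin{equation}\label{eq:small}
K^2\Lambda^{1/\gamma}(1-p)\le1-\chi_0,\qquad(1-p)^{1+\gamma}\Delta\le1 .
\end{equation}
Assume that $\lambda\le\lambda_0$. Fix a weight $W$, and define on $[0,\bar b]\times Z$
\[
\bar f(b,z)=(1-\chi_0)\frac{b}{C_1(b,z)},\qquad\rho(b,z)=\frac{W(b,z)}{s(b,z)} .
\]

\emph{Step 2: if $f(b,z)>\bar f(\tilde b,\tilde z)$, then $C_2(\tilde b,z)<(1-p)C_2(b,z)$.} Write $C=C_2(\cdot,z)$, and put
\[
\varepsilon=\frac{bC'(b)}{C(b)},\qquad r=\frac{C(\tilde b)}{C(b)} .
\]
Since $f(b,z)>0$, we have $\varepsilon>p$. Since $C$ is concave and $C(0)>0$, we have $\varepsilon<1$. The definition of $\Lambda$ gives
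\begin{equation}\label{eq:Lambda}
J_2(\tilde b,z)\le\Lambda J_2(\tilde b,\tilde z),
\end{equation}
so $C_1(\tilde b,\tilde z)\le K\Lambda^{1/\gamma}C(\tilde b)$. Consequently,
\[
\frac{1-\chi_0}{K\Lambda^{1/\gamma}}\,\frac{\tilde b}{C(\tilde b)}\le\bar f(\tilde b,\tilde z)<f(b,z)\le K\,\frac{\varepsilon-p}{C'(b)} .
\]
By (\ref{eq:small}), this implies $\tilde bC'(b)/C(\tilde b)<(\varepsilon-p)/(1-p)$. Now divide the tangent inequality $C(\tilde b)\le C(b)+C'(b)(\tilde b-b)$ by $C(b)$ to obtain
\[
r\le1-\varepsilon+r\,\frac{\tilde bC'(b)}{C(\tilde b)}<1-\varepsilon+r\,\frac{\varepsilon-p}{1-p}.
\]
Thus $r(1-\varepsilon)/(1-p)<1-\varepsilon$, which gives $r<1-p$.

\emph{Step 3: the hypotheses of Lemma \ref{le:rearr}.} Suppose that $f(b,z)>\bar f(\tilde b,\tilde z)$. Step 2 shows that $\tilde b<b$. In particular the two states are distinct, which proves that $f\le\bar f$ everywhere. Since $C'(\tilde b)\ge C'(b)$, Step 2 and (\ref{eq:small}) give
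\[
s(\tilde b,z)\ge r^{-1-\gamma}s(b,z)\ge\Delta\,s(b,z).
\]
Each of $W(\tilde b,\cdot)$ and $s(\tilde b,\cdot)$ is the $Q$-integral of a nonnegative function of $z'$. For $s$, this follows by taking the right derivative of $J_2$ under the integral sign. The definition of $\Delta$ and the monotonicity of $W$ in $b$ now yield
\[
\rho(\tilde b,\tilde z)\le\Delta\,\frac{W(\tilde b,z)}{s(\tilde b,z)}\le\frac{W(b,z)}{s(b,z)}=\rho(b,z).
\]
This is condition (b). Theorem \ref{th:major} is condition (a) for the measure with density $s_tc_t$.

\emph{Step 4: conclusion.} Write $W_t=W(b_t,z_t)$. Since $c_t=C_1(b_t,z_t)$ whenever $b_t>0$, Lemma \ref{le:rearr} gives
\[
\E[W_tc_tv_t]\le\E[W_tc_t\bar f(b_t,z_t)]=(1-\chi_0)\E[W_tb_t].
\]
By (\ref{eq:v}), $\hat b_t-b_t\ge(\lambda-1)(b_t-c_tv_t)$. Hence (\ref{eq:average}) holds with $\eta=\chi_0(\lambda-1)$, and Proposition \ref{pr:average} applies. This proves part (iii) for nearby returns.

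For arbitrary $R_1<R_2$ in $I$, divide $[R_1,R_2]$ into $n$ steps of ratio $\lambda^{1/n}\le\lambda_0$. Transitivity gives part (i), and
\[
B(R_2)\ge\big(1+\chi_0(\lambda^{1/n}-1)\big)^nB(R_1).
\]
Letting $n\to\infty$ and then $\chi_0\uparrow\chi$ proves part (ii).

Finally, let $\Delta=1$ and let $\lambda$ be arbitrary. The functions $\bar f=b/C_1$ and $\rho=W/s$ are then increasing functions of $b$ alone, and $f\le\bar f$. Condition (b) holds, so Step 4 gives (\ref{eq:average}) with $\eta=0$. This completes the proof of part (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:range}]
The definition of $\Lambda$ was used only in (\ref{eq:Lambda}). It therefore suffices to show that
\begin{equation}\label{eq:range}
c(b+y(z),z)\le\Gamma\,c(b+y(\tilde z),\tilde z)\qquad\text{for all }b\ge0\text{ and }z,\tilde z\in Z.
\end{equation}
This holds for the function $x$. Suppose that it holds for some $c\in\mathcal C$, so that $C(\cdot,z)\le\Gamma C(\cdot,\tilde z)$. Let $a$ and $\tilde a$ be the values of $Tc$ at the two states in (\ref{eq:range}), and let $g$ and $\tilde g$ be the corresponding bond choices. If $a>\Gamma\tilde a$, then
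\[
a-\tilde a>(\Gamma-1)\ylo\ge y(z)-y(\tilde z),
\]
so $\tilde g>g\ge0$. But then $a\le C(g,z)\le\Gamma C(\tilde g,\tilde z)=\Gamma\tilde a$, a contradiction. Hence $T$ preserves (\ref{eq:range}).
\end{proof}

\subsection{Proofs of the results in Section \ref{sec:app}}

\begin{proof}[Proof of Proposition \ref{pr:supply}]
Take $w=1$. We begin with part (ii), whose argument is reused in part (i). In both parts $b_t\ge-D$ denotes net holdings. The budget constraints imply
\begin{equation}\label{eq:pv}
\sum_{t=1}^nR^{1-t}y_t=\Big[c_0\sum_{t=1}^nR^{1-t}-b_0\Big]+\sum_{t=1}^nR^{1-t}(c_t-c_0)+R^{-n}b_n .
\end{equation}

(ii) Suppose that an optimal process is stationary. Saving slightly more for one period is feasible, so $m_t\ge\beta R\,\E_tm_{t+1}\ge\E_tm_{t+1}$. The function $\phi(m)=m/(1+m)$ is bounded, strictly increasing and strictly concave, and
\[
\E\phi(m_t)\ge\E\phi(\E_tm_{t+1})\ge\E\phi(m_{t+1}).
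\]
Stationarity forces equality throughout, so $c_{t+1}=c_t$ almost surely. Since $R>1$, the term $R^{-n}b_n$ tends to zero in probability. By (\ref{eq:pv}), the present value of income is known in period $0$. It then equals its conditional expectation, which is a function of $z_0$. This contradicts Assumption \ref{as:basic}.

(i) Continuity follows from Proposition \ref{pr:basic}(iv). If $R\le1$ and $\theta\le\ylo/\yhi$, the shifted income lies in $[\ylo+a,\yhi+a]$ with $a=(1/R-1)D\ge0$. Then $C(0,z)\ge(\ylo+a)/\theta\ge\yhi+a$. An agent at the credit limit stays there, so $B_D(R)=-D$.

Suppose that $B_D$ is bounded along a sequence $R\uparrow1/\beta$. Construct all the stationary processes from the same chain $(z_t)$. The laws of $b_0$ and $c_0$ are tight, and $m_t\le\bar m:=(\ylo-(1-\beta)D)^{-\gamma}$. By stationarity and the Euler inequality,
\[
\E(m_1-m_0)^2=2\E[m_0(m_0-\E_0m_1)]\le2\bar m\,\E[m_0-\beta R\,\E_0m_1]\le2\bar m^2(1-\beta R).
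\]
Hence $c_t-c_0\to0$ in probability for each $t$. In (\ref{eq:pv}), first take $n$ large and then take $R$ close to $1/\beta$. This shows that $\sum_{t\ge1}\beta^{t-1}y_t$ is a limit in probability of variables known in period $0$, which again contradicts Assumption \ref{as:basic}.

(iii) We first show that, in the problem of Section \ref{sec:model}, lowering income from $y$ to $\tilde y=y-a$ raises $B$, for any constant $0\le a<\ylo$. Iterate the two Euler operators from the function $x$. Suppose that the current iterates satisfy
\[
\tilde c(x-a,z)\le c(x,z)-a\qquad\text{for }x\ge\ylo .
\]
Superadditivity of $M_z$ gives $\tilde C\le C-a/\theta\le C-a$. Hence $\tilde g(x-a,z)\ge g(x,z)$, and the next iterates satisfy the same inequality. In the limit, $\tilde g(b+\tilde y(z),z)\ge g(b+y(z),z)$ for all $b\ge0$ and $z$. The stationary processes are therefore ordered pathwise.

Now let $R_1<R_2$ and $y^i=y-(1-1/R_i)D$. The preceding comparison and Theorem \ref{th:rate} give
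\[
B(R_2;y^2)\ge B(R_2;y^1)\ge(R_2/R_1)^\chi B(R_1;y^1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:aiyagari} and \ref{th:huggett}]
Since $\chi>0$, Proposition \ref{pr:supply}(iii) shows that $B_D(R_2)>B_D(R_1)$ whenever $R_1<R_2<1/\beta$ and $B_D(R_1)>-D$. Together with Proposition \ref{pr:supply}(i) and (ii), this proves Theorem \ref{th:huggett}.

Suppose that $k_1>k_2$ both solve (\ref{eq:clear}). Then $R(k_1)<R(k_2)$ and $B_D(R(k_1))>0$, so $B_D(R(k_2))>B_D(R(k_1))$. This is impossible if $R(k)k/w(k)$ is increasing. With $\alpha=kF'/F$ and $\epsilon=-F'w/(kFF'')$, differentiation gives
\[
\frac{d\log(Rk/w)}{d\log k}=1-\frac{\alpha+(1-\alpha)F'/R}{\epsilon}.
\]
When $R<1/\beta$ we have $F'/R\le1-\beta(1-\delta)$. This proves Theorem \ref{th:aiyagari}(ii).

For $F(k)=k^\alpha$, equation (\ref{eq:clear}) becomes
\begin{equation}\label{eq:cd}
\Phi(R):=\frac{R-1+\delta}{R}\,B_D(R)=\frac{\alpha L}{1-\alpha},\qquad1-\delta<R<1/\beta .
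\end{equation}
The function $\Phi$ is continuous, has a nonpositive limit at $1-\delta$, and tends to infinity at $1/\beta$. So a solution exists, and it is unique by part (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sharp}]
(i) Let $Z=\{0,1\}$, $y(0)=1$ and $y(1)=\xi\in(0,1)$. For small $\eta>0$, put
\[
q=\eta^{\gamma-1}/\beta,\qquad Q(0,\{1\})=q,\qquad Q(1,\{1\})=\Lambda_0q .
\]
For small $\eta$ we have $\Lambda=\Lambda_0$. As $\eta\to0$, the odds ratio $\Delta=\Lambda_0(1-q)/(1-\Lambda_0q)$ tends to $\Lambda_0$. Both $\nu(\{1\})$ and the autocorrelation $(\Lambda_0-1)q$ tend to zero.

Fix $\sigma>\Lambda_0^{1/\gamma}$, and let $R=\eta\sigma^{1/\zeta}$, which we may assume is at most $1/2$. With $\sigma_0=\sigma$ and $\sigma_1=\sigma\Lambda_0^{-1/\gamma}>1$, we have
\[
\beta R^{1-\gamma}Q(z,\{1\})=\sigma_z^{-\gamma}.
\]
Put $H_z(k)=\sigma_zk/(1+\sigma_zk)$. Let $\kappa_1=1-1/\sigma_1$ be the positive fixed point of $H_1$, and let $\kappa_0=H_0(\kappa_1)$. We show that $c(x,0)$ is close to $\kappa_0x$ on $(0,2]$.

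For the lower bound, choose positive numbers $k_z<H_z(k_1)$, $z=0,1$. They can be taken arbitrarily close to $\kappa_z$. Suppose that $c\in\mathcal C$ satisfies $c(x,z)\ge k_zx$ on $(0,2]$. For $0<a\le2$ we have $c(Ra+\xi,1)\ge k_1Ra$ and $c(Ra+1,0)\ge k_0a/2$. Hence
\[
J(Ra,z)\le a^{-\gamma}\big[(\sigma_zk_1)^{-\gamma}+\beta R(2/k_0)^{\gamma}\big].
\]
For small $\eta$, uniformly in $\xi$, this gives $C(Ra,z)\ge ak_z/(1-k_z)$, and so $Tc(x,z)\ge k_zx$ on $(0,2]$. The fixed point therefore satisfies this bound.

For the upper bound, suppose that the fixed point satisfies $c(x,1)\le kx+K\xi$ for all $x$. Put $a=x-c(x,z)$. Dropping state $0$ from the Euler inequality gives $c(x,z)\le(\sigma_z/R)\,c(Ra+\xi,1)$. Hence
\[
c(x,z)\le H_z(k)x+\sigma_z(k+K)\xi/R .
\]
Start from $k=1$ and $K=0$, and iterate finitely many times. The iterates of $H_1$ converge to $\kappa_1$, and the constants $K$ do not depend on $\xi$. For fixed $\eta$, therefore, $\limsup_{\xi\to0}\sup_{x\le2}(c(x,0)-\kappa_0x)\le0$.

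Given any two values of $\sigma$, we can now choose $\xi=\xi(\eta)$ so that, for both of them, $c(x,0)\to\kappa_0x$ uniformly on $(0,2]$ as $\eta\to0$. Under the stationary distribution $x_t\le1/(1-R)\le2$, and $x_t\in[1,1+2R]$ when $z_t=0$. Thus $B(R)/R\to1-\kappa_0$, that is,
\[
\frac{B(\eta\sigma^{1/\zeta})}{\eta}\longrightarrow\frac{\sigma^{1/\zeta}}{1+\sigma-\Lambda_0^{1/\gamma}} .
\]
The elasticity of this limit with respect to $\sigma^{1/\zeta}$ is $1-\zeta\sigma/(1+\sigma-\Lambda_0^{1/\gamma})$. It tends to $\chi$ as $\sigma\downarrow\Lambda_0^{1/\gamma}$. Choosing two values of $\sigma$ close to $\Lambda_0^{1/\gamma}$, and then a small $\eta$, proves part (i).

(ii) Choose $\Lambda_0\in(\Delta^*(\gamma),\Delta_0)$, so that $\chi<0$. Part (i) gives an income process with $\Delta<\Delta_0$ and returns $R_1<R_2$ with $B(R_2)<B(R_1)$. Let $\delta=1$, so that $\Phi=B$ in (\ref{eq:cd}). Choose $\alpha$ such that $B(R_2)<\alpha L/(1-\alpha)<B(R_1)$. By Proposition \ref{pr:supply}(i), each of the intervals $(0,R_1)$, $(R_1,R_2)$ and $(R_2,1/\beta)$ contains an equilibrium return.
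\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:positive}]
For small $q>0$, let $N=\lceil q^{-1/2}\rceil$ and
\[
\varphi(R)=\Big(\frac{\beta Rq}{1-\beta R(1-q)}\Big)^{1/\gamma},\qquad\xi=\varphi(1)<1 .
\]
Let $Z=\{0,1,\dots,N\}$, $y(0)=1$, and $y(j)=\xi\beta^{(j-1)/\gamma}$ for $j\ge1$. From state $0$, the chain moves to $1$ with probability $q$ and otherwise stays. From a state $1\le j<N$ it moves to $j+1$. From $N$ it moves to $N$ or to $0$, each with probability $1/2$.

If $R\le1$, then $y(z)^{-\gamma}\ge\beta R\int y(z')^{-\gamma}Q(z,dz')$ for every $z$. Consuming one's income then satisfies the Euler conditions, so $B(R)=0$. Hence there is no equilibrium with $R\le1$.

Fix $\gamma$ and $R\in(1,1/\beta)$, and put $\kappa=1-\theta/R$ and $\bar\kappa=1-\beta^{1/\gamma}/R>\kappa$. We claim that, as $q\to0$,
\begin{equation}\label{eq:spell}
c(b+\xi,1)=(1+o(1))\,\kappa\,(b+\xi/\bar\kappa)\qquad\text{uniformly in }b\ge0 .
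\end{equation}
Let $c_j$ and $b_j$ be the choices on the way through the states $j=1,\dots,N$. The Euler inequality gives $c_j\ge\theta^{j-1}c_1$. The budget constraint then gives
\[
c_1\,\frac{1-(1-\kappa)^N}{\kappa}\le b+\frac{\xi}{\bar\kappa},
\]
which is the upper bound in (\ref{eq:spell}). For the lower bound, let $n$ be the first $j<N$ with $b_j=0$, and let $n=N$ if there is none. Then $c_j=\theta^{j-1}c_1$ for $j\le n$, and
\[
c_1\,\frac{1-(1-\kappa)^n}{\kappa}=b+\xi\,\frac{1-(1-\bar\kappa)^n}{\bar\kappa}-R^{-n}b_n .
\]
Since $\bar\kappa>\kappa$, this implies $c_1\ge\kappa(b+\xi/\bar\kappa)-R^{-n}b_n$. Either $b_n=0$, or $n=N$ and $b_n\le b+N\xi$. As $NR^{-N}\to0$, (\ref{eq:spell}) follows.

Let $b^*$ be the fixed point of the contraction $b\mapsto g(b+1,0)$. The Euler condition at $b^*$ reads
\[
c(b^*+\xi,1)\ge\varphi(R)\big(1+(1-1/R)b^*\big),\quad\text{with equality if }b^*>0 .
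\]
Since $\varphi(R)>\xi$, we must have $b^*>0$. Using (\ref{eq:spell}) and $\varphi(R)\to0$, we obtain
\[
\frac{b^*}{\xi}\longrightarrow\Psi(R):=\frac1\kappa\Big(\frac{R(1-\beta)}{1-\beta R}\Big)^{1/\gamma}-\frac1{\bar\kappa}.
\]
The stationary process satisfies
\[
|b_t-b^*|\le\theta|b_{t-1}-b^*|+(b^*+\xi)1_{\{z_t\ne0\}},
\]
and $\nu(\{z\ne0\})\le q(N+1)\to0$. Taking expectations shows that $B(R)/\xi\to\Psi(R)$.

Now fix $R_2\in(1,1/\beta)$ and let $R_1=1+1/\gamma$. As $\gamma\to\infty$, we have $\Psi(R_2)\to0$. At $R_1$, both $\kappa$ and $\bar\kappa$ are asymptotic to $(1-\log\beta)/\gamma$, while $\bar\kappa-\kappa$ is asymptotic to $\gamma^{-2}$. Hence
\[
\Psi(R_1)\ge\frac{\bar\kappa-\kappa}{\kappa\bar\kappa}\longrightarrow(1-\log\beta)^{-2}>0 .
\]
Since $\delta>0$, taking $\gamma$ large and then $q$ small gives $R_1<R_2$ and $\Phi(R_1)>\Phi(R_2)$ in (\ref{eq:cd}). We also have $\Phi(1)=0$, and $\Phi(R)\to\infty$ as $R\uparrow1/\beta$. Choose $\alpha$ such that $\Phi(R_2)<\alpha L/(1-\alpha)<\Phi(R_1)$. Then each of the intervals $(1,R_1)$, $(R_1,R_2)$ and $(R_2,1/\beta)$ contains an equilibrium return.
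\end{proof}

\end{document}
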